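\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=3.1cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kb}{\bar{k}}
\newcommand{\ka}{\mathcal{K}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Birational geometry of tame toric varieties over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study toric varieties under a nonsplit torus up to birational equivalence.
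We give a numerical condition on the character lattice which forces a toric
variety to be non-ruled, and forces every birational map to another toric
variety to be an isomorphism on the open orbits. We then show that every
non-archimedean local field carries stably rational tori which satisfy this
condition and split over a tamely ramified extension. Voskresenskii's
conjecture that stably rational tori are rational therefore fails over each of
these fields, already for metacyclic splitting groups with cyclic Sylow
subgroups. The case of finite fields is not settled.
\end{abstract}

\section*{Introduction}
Huruguen (\cite{Hu}) classified toric varieties over an arbitrary field $k$ up
to isomorphism. Such a variety is given by a principal homogeneous space under
a torus $T$ and a Galois-stable fan subject to a descent condition. At the other
extreme, the classification of tori up to stable birational equivalence has been
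known since the work of Voskresenskii, Endo--Miyata and
Colliot-Th\'el\`ene--Sansuc (\cite{Vo}, \cite{EM}, \cite{CS}). It is read off
from a flasque resolution of the character lattice.

Birational equivalence lies between the two, and is far less understood.
Stably rational varieties need not be rational (\cite{BCSS}), but Voskresenskii
conjectured that stably rational tori are. Klyachko (\cite{Kl}) proved the
rationality of the cyclotomic tori whose level has at most two prime factors.
The conjecture is described as widely open in the recent paper \cite{FHY}. Our
subject is the case of tamely ramified tori over a local field. Here the
available Galois groups are very restricted: they are metacyclic, and the action
on the inertia subgroup is dictated by the residue field.

In the first part of this paper, the field $k$ is arbitrary. We attach to a
torus an integer, its width, and we call the torus wide if this integer is at
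least $5$ and some element of the Galois group acts by $-1$. Theorem
\ref{rigid} says that a toric variety under a wide torus is not ruled, and that
its function field determines its open orbit. So all the toric models of this
function field are obtained by changing the fan, as in \cite{Hu}.

The proof follows the Noether--Fano method, used by Segre and Manin for minimal
cubic surfaces (\cite{Ma}) and by Iskovskikh and Manin for quartic threefolds
(\cite{IM}). Cheltsov, Dubouloz and Kishimoto (\cite{CDK}) applied it to toric
varieties equipped with a finite group containing many elements of the torus.
No such elements are available here. We bound the singularities of linear
systems with the Cartier operator instead, following the principle that
Frobenius splittings control discrepancies (\cite{HW}). No resolution of
singularities is needed.

In the second part, we construct wide stably rational tori split by a tamely
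ramified extension of any given non-archimedean local field (Theorem
\ref{local}). They come in arbitrarily large families of pairwise
non-birational tori with the same dimension and the same splitting field. The
source of these examples is the failure of cancellation over definite quaternion
orders. This was discovered by Swan (\cite{Sw}), and the idea of measuring it by
the mass formula is due to Vign\'eras (\cite{Vi}). The tame Galois group of a
fixed local field has only finitely many binary dihedral quotients, so we cannot
work with quaternionic ideals directly. We use lattices of large rank over a
quaternion order, and control their width by averaging over a subgroup of
logarithmic size.

We do not reach the unramified case, nor tori over a finite field. Section
\ref{appli} explains why the method stops there.

\section{Birational classification of toric varieties under a wide torus}
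\label{toric}
Let $k$ be a field, $k_s\subseteq\kb$ a separable and an algebraic closure, and
$\Gamma=\op{Gal}(k_s|k)$. Let $T$ be a torus of dimension $d\geqslant1$ over
$k$, with character lattice $M$ and dual lattice $N$. A toric variety under $T$
is a normal geometrically integral $T$-variety $X$ containing a principal
homogeneous space $X_0$ as an open subset. We say that $X$ is ruled if
$k(X)=F(t)$ for a subfield $F\supseteq k$ and an element $t$ transcendental over
$F$. A rational variety of positive dimension is ruled.

\begin{defi}\label{wide}
The width of $T$ (or of $M$) is the integer
$$w(T)=\min_{m\in M\setminus\{0\},\ \nu\in N\setminus\{0\}}\ \
\max_{\sigma\in\Gamma}\ |\pa{\sigma m}{\nu}|.$$
We say that $T$ is wide if $w(T)\geqslant5$ and some element of $\Gamma$ acts on
$M$ by $-1$.
\end{defi}

The aim of this section is the following result.

\begin{thm}\label{rigid}
Let $X$ be a toric variety under a wide torus $T$.
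\begin{enumerate}[(i)]
\item The variety $X$ is not ruled. In particular, it is not rational.
\item Let $X'$ be a toric variety under any torus $T'$ over $k$. Every
birational map $X'\dashrightarrow X$ over $k$ restricts to an isomorphism
$X'_0\to X_0$, equivariant with respect to an isomorphism of $k$-tori $T'\to T$.
\end{enumerate}
\end{thm}

In Section \ref{split} we prove an estimate on a split torus. In Section
\ref{linear} we combine it with the Galois action, and in Section \ref{proofs}
we deduce the theorem.

\subsection{An estimate in the split case}\label{split}
Choose a point of $X_0(k_s)$. It identifies $k_s[X_0]$ with the group algebra
$k_s[M]$, whose monomials we write $\chi^m$. An element $\sigma\in\Gamma$ sends
$\chi^m$ to a scalar multiple of $\chi^{\sigma m}$. The support of a Laurent
polynomial is the set of its exponents.

\begin{notation}
We write $\ka=\kb(X)$. By a valuation we always mean the order of vanishing
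along a prime divisor of a smooth $\kb$-variety with function field $\ka$. If
$v$ is a valuation, we denote by:
\begin{itemize}
\item $\ord_v(\eta)$ the order along this divisor of a nonzero rational
$d$-form $\eta$.
\item $\nu_v\in N$ the linear form $m\mapsto v(\chi^m)$.
\item $a(v)$ the integer $1+\ord_v(\omega)$, where
$\omega=d\log\chi^{m_1}\wedge\dots\wedge d\log\chi^{m_d}$ for a basis $(m_i)$ of
$M$.
\end{itemize}
\end{notation}

For $f\in\kb[M]\setminus\{0\}$, the number $v(f)$ is at least the minimum of
$\nu_v$ on the support of $f$. A primitive vector $\nu\in N$ gives a toric
boundary divisor, whose valuation $v_\nu$ satisfies $\nu_{v_\nu}=\nu$ and
$a(v_\nu)=0$.

\begin{lemma}\label{center}
Let $v$ be a valuation with $\nu_v=0$. Either $v$ comes from a prime divisor of
$X_{0,\kb}$, and then $a(v)=1$, or $a(v)\geqslant2$.
\end{lemma}
\begin{proof}
The valuation is nonnegative on $\kb[M]$, so it has a center $Z$ in
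$X_{0,\kb}$, of codimension $c\geqslant1$. If $c=1$ we are in the first case.
In general, choose \'etale coordinates $x_1,\dots,x_d$ at a general point of $Z$
such that $x_1,\dots,x_c$ vanish on $Z$. There, $\omega$ is a unit times
$dx_1\wedge\dots\wedge dx_d$. If $t$ is a uniformizer of $v$, then for
$i\leqslant c$ we have $x_i=ty_i$ with $v(y_i)\geqslant0$, so
$dx_i=t\,dy_i+y_i\,dt$. Hence $\ord_v(\omega)\geqslant c-1$.
\end{proof}

\begin{prop}\label{cartier}
Let $\Delta\subset M\otimes\mathbb R$ be a polytope, and let $l>0$ be such that
$\Delta-\Delta$ contains no vector $sm$ with $m\in M\setminus\{0\}$ and $s>l$.
Let $f\in\kb[M]$ be nonzero, with support $S\subseteq\Delta$. Then, for every
valuation $v$,
$$v(f)\leqslant\min_{m\in S}\pa{m}{\nu_v}+l\,a(v).$$
\end{prop}
\begin{proof}
Assume first that $k$ has characteristic $p>0$. We use the Cartier operator $C$
on rational $d$-forms (see \cite{BK}, Section 1.3). It is additive, satisfies
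$C(u^p\eta)=uC(\eta)$, and preserves regular forms on any smooth model of
$\ka$. Moreover $C(\chi^m\omega)$ equals $\chi^{m/p}\omega$ if $m\in pM$, and
$0$ otherwise.

Let $\eta$ be a form with $C(\eta)\neq0$, and $t$ a uniformizer of $v$. Write
$\eta=t^{pi}\eta_0$ with $i=\lfloor\ord_v(\eta)/p\rfloor$. Then
$\ord_v(\eta_0)\geqslant0$, so $\ord_v(C\eta)\geqslant i$. This gives
\begin{equation}\label{C}
1+\ord_v(C\eta)\geqslant\frac{1+\ord_v(\eta)}{p}.
\end{equation}

Let $m_0$ be a vertex of the convex hull of $S$ at which $\nu_v$ is minimal.
For $e$ large, let $j$ be the largest integer with $jl<p^e$. Two distinct
lattice points of $j\Delta$ are never congruent modulo $p^eM$, since otherwise
$\Delta-\Delta$ would contain $(p^e/j)m$ for some $m\neq0$. The exponent $jm_0$
occurs in $f^j$, because $m_0$ is a vertex. So $0$ is an exponent of
$\chi^{-jm_0}f^j$, and it is the only one in $p^eM$. Consequently
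$$C^e(\chi^{-jm_0}f^j\omega)=c\,\omega\quad\text{with }c\in\kb^\times.$$
Applying \eqref{C} $e$ times, we obtain
$$j\,\bigl(v(f)-\pa{m_0}{\nu_v}\bigr)\leqslant(p^e-1)\,a(v).$$
As $e$ tends to infinity, $(p^e-1)/j$ tends to $l$. This proves the inequality.

Assume now that $k$ has characteristic $0$. Choose a smooth affine model $U$ of
$\ka$ on which $v$ is given by a smooth prime divisor $Y=\{t=0\}$. After
shrinking $U$, we may assume that $U\setminus Y$ is an open subset of
$X_{0,\kb}$, that $t^{-v(f)}f$ and the $t^{-v(\chi^{m_i})}\chi^{m_i}$ are units
on $U$, and that $t^{1-a(v)}\omega$ generates $\Omega^d_U$. These data and
properties spread out over a finitely generated subring of $\kb$. After
localizing this ring, the nonzero coefficients of $f$ are units, and $U$ and $Y$
are smooth with geometrically integral fibers. In the geometric fiber over a
closed point, the quantities $S$, $v(f)$, $\nu_v$ and $a(v)$ are unchanged, and
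the first case applies.
\end{proof}

\begin{rem}\label{monomial}
Taking $f=1$, we see that $a(v)\geqslant0$ for every $v$. If $a(v)=0$, then
$v(f)$ equals the minimum of $\nu_v$ on the support of $f$, for every nonzero
$f\in\kb[M]$.
\end{rem}

\subsection{Linear systems defined over $k$}\label{linear}
We now assume that $T$ is wide. Fix a $k$-vector subspace $V\subset k(X)$ of
finite dimension at least $2$. We write $v(V)$ for the minimum of a valuation
$v$ on $V\setminus\{0\}$.

The ring $k_s[M]$ is factorial. So there is an element $b\in k_s(X)^\times$,
unique up to a unit of $k_s[M]$, such that the elements of $bV$ are Laurent
polynomials without common factor. They have no common factor over $\kb$ either.
Let $\Delta$ be the convex hull of the union of their supports, and
$z\in M\otimes\Q$ the average of its vertices.

By uniqueness of $b$, each $\sigma\in\Gamma$ sends $\Delta$ to a translate of
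itself. Hence $\Delta_0=\Delta-z$ is $\Gamma$-stable. In particular it is
symmetric, and $\Delta-\Delta=2\Delta_0$.

\begin{notation}
For $\nu\in N$ and a valuation $v$, we put
$$h(\nu)=\max_{\Delta_0}\nu,\qquad
\lambda=\min_{\nu\in N\setminus\{0\}}h(\nu),\qquad
\mu(v)=v(\theta)+v(V),$$
where $\theta=b\chi^{-z}\in\ka^\times\otimes\Q$. Thus
$\mu(v)=v(bV)-\pa{z}{\nu_v}$.
\end{notation}

The minimum $\lambda$ exists because $\Delta_0$ has rational vertices. As
$\dim V\geqslant2$, the polytope $2\Delta_0$ contains a nonzero element of $M$,
hence its whole orbit. Therefore $\lambda\geqslant w(T)/2\geqslant5/2$. We
define
$$\delta(v)=\ord_v(\omega)-\mu(v)/\lambda.$$

\begin{prop}\label{canonical}
One has $\delta(v)\geqslant0$ for every valuation $v$. Equality holds if $v$
comes from a prime divisor of $X_{0,\kb}$. Any other valuation with
$\delta(v)=0$ satisfies $a(v)=0$.
\end{prop}
\begin{proof}
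Choose $\nu\neq0$ with $h(\nu)=\lambda$. If $sm\in2\Delta_0$ with $s>0$ and
$m\in M\setminus\{0\}$, then $s|\pa{\sigma m}{\nu}|\leqslant2\lambda$ for all
$\sigma$, so $5s\leqslant2\lambda$. Proposition \ref{cartier} thus applies to
$\Delta$ with $l=2\lambda/5$. We apply it to an element of $bV$ whose support
contains a point where $\nu_v$ is minimal on $\Delta$. This gives
$\mu(v)\leqslant-h(\nu_v)+2\lambda a(v)/5$, that is,
$$\delta(v)\geqslant\frac35\,a(v)-1+\frac{h(\nu_v)}{\lambda}.$$
If $\nu_v\neq0$, then $h(\nu_v)\geqslant\lambda$, so
$\delta(v)\geqslant3a(v)/5$. If $\nu_v=0$ and $a(v)\geqslant2$, then
$\delta(v)\geqslant1/5$. By Lemma \ref{center}, the remaining valuations come
from prime divisors of $X_{0,\kb}$. For those,
$\ord_v(\omega)=\mu(v)=0$.
\end{proof}

\subsection{Birational maps}\label{proofs}
We first compare two wide tori.

\begin{prop}\label{twowide}
Let $X$ and $X'$ be toric varieties under wide tori $T$ and $T'$. Every
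$k$-isomorphism $k(X)\simeq k(X')$ sends $k[X_0]$ onto $k[X'_0]$.
\end{prop}
\begin{proof}
Identify the two function fields and fix $V$ as in Section \ref{linear}. We mark
with a prime the objects attached to $V$ and $X'$.

We claim that $\delta=\delta'$. By symmetry, we may assume that
$\lambda\leqslant\lambda'$. Put
$$\rho=(\omega'/\omega)\,(\theta/\theta')^{1/\lambda'}\in\ka^\times\otimes\Q.$$
For every valuation $v$ we have
\begin{equation}\label{rho}
v(\rho)=\delta'(v)-\ord_v(\omega)+\mu(v)/\lambda'.
\end{equation}
By Proposition \ref{canonical}, this is nonnegative if $v$ comes from a prime
divisor of $X_{0,\kb}$. So some power $\rho^j$, with $j>0$, is represented by a
Laurent polynomial in $\kb[M]$. Let $m$ be one of its exponents.

Choose $\nu$ with $h(\nu)=\lambda$. It is primitive. For $v=v_{\sigma\nu}$ we
have $\ord_v(\omega)=-1$ and $\mu(v)=-\lambda$. Thus \eqref{rho} gives
$$\pa{m}{\sigma\nu}\geqslant j(1-\lambda/\lambda')\geqslant0
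\qquad\text{for all }\sigma\in\Gamma.$$
The orbit of $\nu$ is symmetric, so all these numbers vanish. Hence
$\lambda=\lambda'$, and $m=0$ because $w(T)>0$. So $\rho^j$ is constant, and
\eqref{rho} proves the claim.

Now consider $G=\omega/\omega'\in k_s(X)$. If $v$ comes from a prime divisor of
$X_{0,\kb}$, then $\delta'(v)=\delta(v)=0$, so $\ord_v(\omega')$ is $0$ or $-1$.
It follows that $G\in k_s[M]$. The group $\Gamma$ multiplies $\omega$ and
$\omega'$ by signs, so the support $S$ of $G$ is $\Gamma$-stable.

Let $v$ come from a prime divisor of $X'_{0,\kb}$. Then $\delta(v)=0$. Suppose
that $a(v)=0$. Then $v(G)=-1$, so the minimum of $\nu_v$ on $S$ is $-1$, by
Remark \ref{monomial}. Since $S$ is symmetric, it contains an element $m\neq0$
with $|\pa{\sigma m}{\nu_v}|\leqslant1$ for all $\sigma$. This contradicts
$w(T)\geqslant5$. So $v$ comes from a prime divisor of $X_{0,\kb}$.

As $X'_0$ is smooth, we conclude that $k[X_0]\subseteq k[X'_0]$. The other
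inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
$(i)$ Suppose that $k(X)=F(t)$, and take for $V$ the span of $1$ and $t$. Then
$\ka=F_1(t)$ with $F_1=\kb F$. Each closed point of $\mathbb P^1_{F_1}$ gives a
valuation $v$, with a degree $\deg v$. Write $\omega=u\,dt\wedge\eta$, where
$u\in\ka^\times$ and $\eta$ is a $(d-1)$-form of $F_1$. Principal divisors have
degree $0$, so summing over these valuations we get
$$\sum_v\deg v\cdot\ord_v(\omega)=-2,\qquad
\sum_v\deg v\cdot\mu(v)=\sum_v\deg v\cdot v(V)=-1.$$
Proposition \ref{canonical} gives $-2+1/\lambda\geqslant0$. This contradicts
$\lambda\geqslant5/2$.

$(ii)$ Identify $k(X)$ and $k(X')$, and let $F=k(T')$. The torus $T_F$ is wide,
since $F$ is linearly disjoint from $k_s$. Translation by the generic point of
$T'$ is an $F$-automorphism of $F(X')=F(X)$. By Proposition \ref{twowide}, it
preserves $F[X_0]$. So it preserves the units of $k_s(T')[M]$. In other words,
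for each $m\in M$ there are $m_1\in M$ and $c\in k_s(T')^\times$ such that
$$\chi^m(t\cdot x)=c(t)\,\chi^{m_1}(x)$$
as rational functions of $(t,x)\in(T'\times X'_0)_{k_s}$.

The action of $T'$ on $X'_0$ is transitive, so every component of the divisor of
the left-hand side dominates both factors. No component of the divisor of the
right-hand side does. Hence this divisor is zero, and $\chi^m$ is a unit on
$X'_{0,k_s}$, that is, a scalar multiple of a monomial.

Over $k_s$, the birational map is therefore a homomorphism $T'\to T$ followed by
a translation. A birational homomorphism of tori is an isomorphism. It is
defined over $k$, because the Galois module $M$ is
$k_s[X_0]^\times/k_s^\times$, and similarly for $T'$.
\end{proof}

\begin{rem}
In particular, the group of birational automorphisms of a wide torus $T$ is
$T(k)\rtimes\op{Aut}_\Gamma(M)$.
\end{rem}

\section{Tamely ramified tori over a local field}\label{tame}
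Fix a prime power $q$, which will be the cardinality of the residue field. In
Section \ref{group} we define a sequence of metacyclic groups, and in Section
\ref{lattices} a family of lattices for each of them. We show in Section
\ref{stable} that all the corresponding tori are stably rational, and in Section
\ref{count} that many of them are wide.

\subsection{The group $\Gamma$}\label{group}
Let $f>q+1$ be a prime number, and put
$$n=\frac{q^f+1}{q+1}=\sum_{i=0}^{f-1}(-q)^i.$$
This is an odd integer, prime to $q$, and $n\geqslant2^{f-2}$.

\begin{lemma}\label{order}
The order of $q$ modulo any prime divisor $\ell$ of $n$ is $2f$. In particular,
$\ell\equiv1\pmod{2f}$.
\end{lemma}
\begin{proof}
We have $(-q)^f\equiv1\pmod\ell$. If $-q\equiv1$, then $n\equiv f$, so $\ell=f$
divides $q+1$, which is impossible. So $-q$ has odd order $f$, and $q$ has order
$2f$.
\end{proof}

From now on, $\Gamma$ denotes the finite group
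$$\Gamma=\langle\sigma,\tau\mid\tau^n=\sigma^{4f}=1,\
\sigma\tau\sigma^{-1}=\tau^q\rangle=\Z/n\Z\rtimes\Z/4f\Z.$$
Its Sylow subgroups are cyclic, since $n$ is prime to $4f$.

\begin{notation}
We denote by:
\begin{itemize}
\item $y=\sigma^f$. It has order $4$, and $y\tau y^{-1}=\tau^{-1}$.
\item $H=\langle\sigma^4\rangle$, of order $f$. One has
$\langle\sigma\rangle=\langle y\rangle\times H$.
\item $C=\langle\tau,y^2\rangle$, a normal cyclic subgroup of order $2n$. The
subgroup $\Gamma_1=C\rtimes H$ has index $2$ in $\Gamma$.
\item $\zeta$ a primitive $n$-th root of unity in $\mathbb C$. We let $H$ act on
$\Q(\zeta)$ by $\sigma^4(\zeta)=\zeta^{q^4}$.
\item $E=\Q(\zeta)^H$, and $F$ the fixed field of $\zeta\mapsto\zeta^q$. As
$q^f\equiv-1\pmod n$, the field $F$ is totally real, and $E$ is a totally
imaginary quadratic extension of $F$.
\item $g=[F:\Q]=\varphi(n)/2f$, and $d_F$ the discriminant of $F$.
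\end{itemize}
\end{notation}

\begin{lemma}\label{disc}
For $f$ large enough, $d_F^{1/g}\geqslant n^{1-1/f}$.
\end{lemma}
\begin{proof}
The root discriminant of $\Q(\zeta)$ is $n\prod_{\ell|n}\ell^{-1/(\ell-1)}$. By
Lemma \ref{order}, it is at least $n^{1-1/(2f)}$.

Suppose that $n$ is not a prime power. The inertia group at a prime $\ell$ fixes
the $\ell'$-th roots of unity for any other prime $\ell'$ dividing $n$, whereas
$\op{Gal}(\Q(\zeta)|F)$ acts faithfully on them. So $\Q(\zeta)|F$ is unramified
at all finite places, and the two fields have the same root discriminant.

If $n$ is a power of $\ell$, the extension $\Q(\zeta)|F$ is ramified at a single
prime, of norm $\ell$, and the ramification is total and tame. The ratio of the
root discriminants is then $\ell^{(2f-1)/\varphi(n)}$. This is at most
$n^{1/(2f)}$ as soon as $\varphi(n)\geqslant4f^2$, which holds for $f$ large.
\end{proof}

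\subsection{The lattices $M_x$}\label{lattices}
Consider the totally definite quaternion algebra
$$A=\Q(\zeta)\oplus j\,\Q(\zeta),\qquad j^2=-1,\qquad
juj^{-1}=\bar u\quad(u\in\Q(\zeta)).$$
We let $\tau$ and $y$ act on $A$ by left multiplication by $\zeta$ and $j$. We
let $H$ act by the ring automorphisms which extend its action on $\Q(\zeta)$ and
fix $j$. This defines a representation of $\Gamma$ over $\Q$, in which $y^2$
acts by $-1$. It is irreducible, because $A$ is a division algebra generated by
$\zeta$ and $j$. Its endomorphisms are the right multiplications by the elements
of
$$D=A^H=E\oplus jE.$$
This is a totally definite quaternion algebra over $F$.

Let $\mathfrak b$ be the ideal of $\Z[\zeta]$ generated by
$2\prod_{\ell|n}(1-\zeta^{n/\ell})$. It is stable under all automorphisms of
$\Q(\zeta)$. Thus
$$P=\mathfrak b\oplus j\mathfrak b\subset A$$
is a $\Gamma$-lattice of rank $2\varphi(n)$, induced from the
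$\Gamma_1$-lattice $\mathfrak b$.

\begin{notation}
A hat denotes the tensor product with $\widehat\Z$, and a superscript $1$
denotes the group of elements of reduced norm $1$. For $x\in\widehat D^1$ we put
$$M_x=A\cap\widehat Px,\qquad L_x=M_x^H.$$
\end{notation}

Each $M_x$ is a $\Gamma$-lattice spanning $A$. To describe $L_x$, consider the
order $R=\mo_E\oplus j\mo_E$ of $D$. We have $P^H=R\,(\mathfrak b\cap E)$. Let
$t$ be a finite idele of $E$ generating the ideal $\mathfrak b\cap E$. Then
\begin{equation}\label{Lx}
L_x=D\cap\widehat Rtx.
\end{equation}
So $L_x$ is a locally principal left $R$-lattice in $D$.

Fix a maximal order $\mo\supseteq R$ of $D$. By a class we mean an isomorphism
class of left $\mo$-lattices in $D$, that is, an orbit under right
multiplication by $D^\times$.

\begin{rem}\label{invariant}
An isomorphism of $\Gamma$-lattices $M_x\to M_{x'}$ is a right multiplication by
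an element of $D^\times$. Hence the class of $\mo L_x$ depends only on the
isomorphism class of $M_x$.
\end{rem}

\subsection{Stable rationality}\label{stable}
Let $K|k$ be any Galois extension with group $\Gamma$. We write $T(M)$ for the
$k$-torus whose character lattice is the $\Gamma$-lattice $M$.

The next lemma uses Klyachko's tensor product argument (\cite{Kl}, see also
\cite{FHY}). We include the proof.

\begin{lemma}\label{base}
The torus $T(P)$ is stably rational.
\end{lemma}
\begin{proof}
The group $\Gamma_1$ acts on the set $C=\Gamma_1/H$, compatibly with the
decomposition of $C$ into its Sylow subgroups $C_\ell$, for $\ell|2n$. Let
$C'_\ell$ be the quotient of $C_\ell$ by its subgroup of order $\ell$. Consider
the surjection of permutation lattices
$$\pi_\ell:\Z[C_\ell]\to\Z[C'_\ell]$$
as a complex in degrees $0$ and $1$. The tensor product of these complexes gives
an exact sequence
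$$0\to J\to P^0\to P^1\to\dots\to P^s\to0,$$
where the $P^i$ are permutation lattices and $J=\bigotimes_\ell\ker\pi_\ell$.

The lattice $J$ is the ideal of $P^0=\Z[C]$ generated by
$(1-y^2)\prod_{\ell|n}(1-\tau^{n/\ell})$. Every non-faithful character of $C$
vanishes on it. Therefore the map $\tau\mapsto\zeta$, $y^2\mapsto-1$ induces a
$\Gamma_1$-isomorphism $J\simeq\mathfrak b$.

Averaging gives an equivariant section of $\pi_\ell$ once $\ell$ is inverted.
So, after localizing at any prime number, all the $\pi_\ell$ but at most one are
split. The localized complex $P^\bullet$ is then the direct sum of a
contractible complex and a complex in degrees $0$ and $1$. It follows that the
exact sequence
$$0\to P^0/J\to P^1\to\dots\to P^s\to0$$
splits locally at every prime. It splits globally, since $\op{Ext}^1$ commutes
with localization. Thus $(P^0/J)\oplus P^2\oplus P^4\oplus\cdots$ is isomorphic
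to $P^1\oplus P^3\oplus\cdots$, and $J$ is the kernel of a surjection between
permutation lattices.

Inducing to $\Gamma$, we get an exact sequence $0\to P\to P'\to P''\to0$ with
$P'$ and $P''$ permutation lattices. The tori $T(P')$ and $T(P'')$ are rational.
By Hilbert's Theorem 90, the $T(P'')$-torsor $T(P')\to T(P)$ is generically
trivial. So $T(P)\times T(P'')$ is rational.
\end{proof}

\begin{prop}\label{stably}
For every $x\in\widehat D^1$, the torus $T(M_x)$ is stably rational.
\end{prop}
\begin{proof}
The $F$-group $SL_2(D)$ is simply connected, absolutely almost simple and
isotropic. By strong approximation (\cite{PR}, Theorem 7.12), $SL_2(D)$ is dense
in $SL_2(\widehat D)$. The latter group acts on row vectors in $\widehat A^2$,
and the stabilizer of $\widehat P^2$ is open. So we can write
$\op{diag}(x,1)=u\alpha$, where $\widehat P^2u=\widehat P^2$ and
$\alpha\in SL_2(D)$. Then
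$$M_x\oplus P=(P\oplus P)\alpha\simeq P\oplus P$$
as $\Gamma$-lattices. Hence $T(M_x)\times T(P)\simeq T(P)^2$, and we conclude by
Lemma \ref{base}.
\end{proof}

\subsection{Existence of wide lattices}\label{count}
We need two classical formulas. In both, $\mo'$ is any maximal order of $D$, and
$\mathfrak p$ runs over the finite primes of $F$ at which $D$ ramifies.
\begin{itemize}
\item The mass formula for the norm one group (\cite{Sh}, in rank one; see also
\cite{Vi}):
\begin{equation}\label{mass}
\sum_{x\in\widehat{\mo'}^1\backslash\widehat D^1/D^1}
\frac1{|D^1\cap x^{-1}\widehat{\mo'}^1x|}
=\frac{d_F^{3/2}\,\zeta_F(2)}{(2\pi)^{2g}}
\prod_{\mathfrak p}(\mathrm N\mathfrak p-1).
\end{equation}
\item The zeta function of $\mo'$ (\cite{Voi}, Chapter 26). For $s>1$, with $I$
running over the nonzero left ideals of $\mo'$, or over its nonzero right
ideals,
\begin{equation}\label{hey}
\sum_I[\mo':I]^{-s}=\zeta_F(2s)\,\zeta_F(2s-1)
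\prod_{\mathfrak p}(1-\mathrm N\mathfrak p^{1-2s}).
\end{equation}
\end{itemize}

\begin{prop}\label{many}
The lattices $\mo L_x$, for $x\in\widehat D^1$, represent at least
$(8\pi^2)^{-g}d_F^{3/2}$ classes.
\end{prop}
\begin{proof}
Let $\mo'=D\cap t^{-1}\widehat\mo t$, a maximal order. By \eqref{mass}, the set
$\widehat{\mo'}^1\backslash\widehat D^1/D^1$ has at least
$(4\pi^2)^{-g}d_F^{3/2}$ elements. By \eqref{Lx}, the lattices $\mo L_x$ and
$\mo L_{x'}$ have the same class if and only if $x'=ux\alpha$ for some
$u\in\widehat{\mo'}^\times$ and $\alpha\in D^\times$. In that case
$\op{nrd}(\alpha)=\op{nrd}(u)^{-1}$ is a unit of $\mo_F$.

Suppose that also $x''=u_1x\alpha_1\in\widehat D^1$, with
$\op{nrd}(\alpha_1)=\varepsilon^2\op{nrd}(\alpha)$ for some
$\varepsilon\in\mo_F^\times$. Then
$$x''=(\varepsilon u_1u^{-1})\,x'\,(\varepsilon^{-1}\alpha^{-1}\alpha_1),$$
and both outer factors have reduced norm $1$. So each class comes from at most
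$|\mo_F^\times/(\mo_F^\times)^2|=2^g$ double cosets.
\end{proof}

We now bound the number of classes coming from lattices which are not wide. The
lattice $M_x$ has rank $f$ over an order of $D$. We pass to the rank one lattice
$L_x$ by summing over $H$. This only costs a power of $f$, which is negligible
compared with $n$.

\begin{prop}\label{few}
Put $B=(64f^6n)^g$. The lattices $\mo L_x$ such that $M_x$ is not wide represent
at most $2\cdot4^gB^{5/4}$ classes.
\end{prop}
\begin{proof}
Write $M=M_x$ and $L=L_x$, and assume that $M$ is not wide. As $y^2$ acts by
$-1$, there are nonzero $m\in M$ and $\nu\in\op{Hom}(M,\Z)$ with
\begin{equation}\label{four}
|\pa{\gamma m}{\nu}|\leqslant4\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
This property is preserved if $m$ or $\nu$ is replaced by a translate under
$\Gamma$. By irreducibility, the translates of $m$ span $A$, and those of $\nu$
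span its dual. So we may assume that
$$m_1=\sum_{\gamma\in H}\gamma m\in L$$
is nonzero, and that $\nu$ does not vanish on $L$.

Let $R^\vee=\op{Hom}(R,\Z)$, with the left action
$(r'\phi)(r)=\phi(rr')$. The trace form of $D$ identifies $R^\vee$ with
$R\,\mathfrak d_E^{-1}$, where $\mathfrak d_E$ is the different of $E$. So it is
a locally principal left $R$-lattice. The map
$$\beta:L\to R^\vee,\qquad u\mapsto(r\mapsto\pa{ru}{\nu})$$
is $R$-linear and nonzero. It is injective because $D$ is a division algebra.

The index of $\beta(Rm_1)$ in $R^\vee$ is the absolute value of the determinant
of the bilinear form $(r,r')\mapsto\pa{rr'm_1}{\nu}$ on $R$. Hence, for any
basis $r_1,\dots,r_{4g}$ of $D$ over $\Q$ contained in $R$,
$$[R^\vee:\beta(Rm_1)]\leqslant
\bigl|\det\bigl(\pa{r_ir_{i'}m_1}{\nu}\bigr)_{i,i'}\bigr|.$$
The periods $\eta_a=\op{Tr}_{\Q(\zeta)|E}(\zeta^a)$ span $E$ over $\Q$, so we
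can choose the $r_i$ among the $\eta_a$ and the $j\eta_a$. Left multiplication
by such an element acts on $A$ as a sum of $f$ elements of $\Gamma$. By
\eqref{four}, every entry of the matrix has absolute value at most $4f^3$.
Hadamard's inequality gives
$$[R^\vee:\beta(L)]\,[L:Rm_1]\leqslant(4f^3)^{4g}(4g)^{2g}
=(64f^6g)^{2g}\leqslant B^2.$$
So one of these two indices is at most $B$.

For any locally principal left $R$-lattice $L'$, one has
$[\mo L':L']=[\mo:R]$. So the two indices do not change when all the lattices
are multiplied by $\mo$. Thus $\mo L$ is isomorphic either to a left
$\mo$-sublattice of $\mo R^\vee$ of index at most $B$, or to a left
$\mo$-lattice containing $\mo$ with index at most $B$.

Lattices over a maximal order are locally principal. So the lattices of the
first kind are as numerous as the left ideals of $\mo$ of index at most $B$.
Those of the second kind correspond, by inversion, to the right ideals of $\mo$
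of index at most $B$. By \eqref{hey} with $s=5/4$, each of these two numbers is
at most
$$B^{5/4}\zeta_F(5/2)\zeta_F(3/2)\leqslant
B^{5/4}\bigl(\zeta_\Q(5/2)\zeta_\Q(3/2)\bigr)^g\leqslant4^gB^{5/4}.\qedhere$$
\end{proof}

\begin{thm}\label{exist}
Let $f$ be a prime number, large enough in terms of $q$, and let $K|k$ be a
Galois extension with group $\Gamma$. There exist at least $n^g$ tori over $k$,
of dimension $2\varphi(n)$ and split by $K$, which are stably rational, not
ruled, and pairwise not birational.
\end{thm}
\begin{proof}
Let $f$ tend to infinity. Since $n\geqslant2^{f-2}$, we have $f=n^{o(1)}$. By
Lemma \ref{disc} and Proposition \ref{many}, the lattices $\mo L_x$ represent at
least $n^{(3/2-o(1))g}$ classes. By Proposition \ref{few}, at most
$n^{(5/4+o(1))g}$ of these classes come from a lattice $M_x$ which is not wide.

By Remark \ref{invariant}, for $f$ large there are at least $n^g$ pairwise
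non-isomorphic wide lattices $M_x$. The tori $T(M_x)$ are stably rational by
Proposition \ref{stably}. By Theorem \ref{rigid}, they are not ruled, and no two
of them are birational.
\end{proof}

\subsection{Applications}\label{appli}
We can now state the main result.

\begin{thm}\label{local}
Let $k$ be a non-archimedean local field. There exists a smooth projective toric
variety over $k$ which is stably rational but not ruled, and whose torus is
split by a tamely ramified extension with cyclic Sylow subgroups. Moreover, one
can find arbitrarily many pairwise non-birational such varieties, of the same
dimension and split by the same extension.
\end{thm}
\begin{proof}
Let $q$ be the cardinality of the residue field and $\varpi$ a uniformizer.
Choose $f$ as in Theorem \ref{exist}, and let $k'$ be the unramified extension
of $k$ of degree $4f$. It contains the $n$-th roots of unity, since $n$ divides
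$q^{2f}-1$. So $K=k'(\varpi^{1/n})$ is a tamely ramified Galois extension of
$k$.

Its inertia group is cyclic of order $n$. The lift of Frobenius which fixes
$\varpi^{1/n}$ has order $4f$, and acts on the inertia group by the $q$-th
power. So $\op{Gal}(K|k)\simeq\Gamma$, and Theorem \ref{exist} applies. Finally,
every torus has a smooth projective equivariant compactification (\cite{CHS}).
\end{proof}

\begin{rem}
A real torus is a product of copies of $\mathbb G_m$, of the circle and of
$R_{\mathbb C|\mathbb R}(\mathbb G_m)$, so it is rational. Voskresenskii's
conjecture thus holds over a local field if and only if the field is
archimedean.
\end{rem}

\begin{rem}
The proof is a counting argument. It does not single out an explicit wide
lattice, and we have made no attempt to lower the dimension.
\end{rem}

All our examples are ramified. By a theorem of Chistov (\cite{Ch}), the
conjecture for cyclic splitting fields comes down to the cyclotomic tori. This
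covers unramified tori and tori over finite fields, and leaves the following
question open.

\begin{question}
Let $K|k$ be cyclic of degree $r$. Is the torus with character lattice
$\Z[x]/(\Phi_r(x))$ rational, a generator of the Galois group acting by
multiplication by $x$?
\end{question}

Theorem \ref{rigid} does not apply to this torus, because it has width $1$.
Indeed, the element $\prod_{\ell|r}(1-x^{r/\ell})$ of $\Z[x]/(x^r-1)$ has all
its coefficients in $\{0,\pm1\}$. These coefficients are the values of a nonzero
linear form on $\Z[x]/(\Phi_r(x))$ along the orbit of $1$.

\end{document}
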